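\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\QQbar}{\overline{\bbQ}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\title{Points of bounded degree on dynamical modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

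\begin{document}

\begin{abstract}
We prove that the gonality of every dynamical modular curve for the family $z^2+c$ is comparable to its degree over the $c$-line. For each $d$, this determines up to a factor of four in that degree which portraits occur infinitely often over number fields of degree at most $d$. For $d=4$ and $d=5$ we find the exact list, extending the classifications of Faber, Doyle--Krumm, and Doyle--Galarraga.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. Up to a linear change of coordinate, a quadratic polynomial over $K$ has the form $f_c(z)=z^2+c$ with $c\in K$. A point is {\bf preperiodic} for $f_c$ if its forward orbit is finite, and the number of steps it takes to enter a cycle is its {\bf preperiod}. Joining each preperiodic point in $K$ to its image produces a finite directed graph $G(f_c,K)$; the fixed point at infinity is left out. Any finite directed graph in which all out-degrees equal $1$ is called a {\bf portrait}.

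\subsection{Infinitely occurring portraits}
A conjecture of Morton and Silverman \cite{MS} predicts that only finitely many portraits $G(f_c,K)$ arise when $[K:\bbQ]$ is bounded. We are concerned with those that arise infinitely often. For a number field $k$ and $d\ge1$, let $\Gamma_k(d)$ be the set of portraits $\calP$, up to isomorphism, with the following property: for infinitely many $c\in\QQbar$ there is an extension $K/k$ of degree \emph{at most} $d$ such that $c\in K$ and $G(f_c,K)\cong\calP$. We put $\Gamma(d)=\Gamma_\bbQ(d)$.

Faber \cite{Faber} found the $7$ portraits in $\Gamma(1)$. Doyle and Krumm \cite[Thm.~1.5]{DK} found the $17$ portraits in $\Gamma(2)$, and Doyle and Galarraga \cite{DG} the $19$ portraits in $\Gamma(3)$. For general $d$, Doyle and Krumm \cite[Thm.~1.11]{DK} deduced from work of Doyle and Poonen \cite{DP} that $\Gamma(d)$ is finite.

\subsection{Main results}
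Let $\nu(n)=\sum_{m\mid n}\mu(n/m)2^m$ be the number of points of period $n$ of a general quadratic polynomial, and let $k_n$ be the number of $n$-cycles in a portrait $\calP$. Following \cite{DK}, we say that $\calP$ is {\bf generic} if all in-degrees are $0$ or $2$, $k_n\le\nu(n)/n$ for all $n$, and $k_1\ne1$. Every member of $\Gamma_k(d)$ is generic (see \S\ref{sec:curves}). If $\calP$ is generic and has $2t$ vertices of preperiod at least $2$, we define its {\bf index} to be
\begin{equation}\label{eq:index}
D(\calP):=2^t\prod_{n\ge1}\ \prod_{i=0}^{k_n-1}\bigl(\nu(n)-in\bigr).
\end{equation}
In these terms, $\Gamma(1)$ and $\Gamma(2)$ consist of the generic portraits of index at most $6$ and at most $12$, and the two further members of $\Gamma(3)$ have indices $16$ and $18$. Our first theorem shows that the index governs the problem in every degree.

\begin{thm}\label{thm:all}
Let $\calP$ be a generic portrait, $k$ a number field, and $d\ge1$.
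\begin{enumerate}[\rm(a)]
\item If $D(\calP)\le4d$, then $\calP\in\Gamma_k(d)$.
\item If $\calP\in\Gamma(d)$, then $D(\calP)\le16d$.
\item If $\calP\in\Gamma_k(d)$, then $D(\calP)\le28d$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:size}
As $d\to\infty$, the largest number of vertices of a portrait in $\Gamma_k(d)$ is $(2+o(1))\log_2d$, and the largest length of a cycle in such a portrait is $\log_2d+O(1)$. Both estimates are uniform in $k$.
\end{cor}

In the first two open degrees we obtain the exact answer.

\begin{thm}\label{thm:five}
The following conditions on a portrait $\calP$ are equivalent:
\begin{enumerate}[\rm(i)]
\item For infinitely many $c$ there is a quartic field $K\ni c$ with $G(f_c,K)\cong\calP$.
\item $\calP\in\Gamma(5)$.
\item $\calP$ is generic and $D(\calP)\le24$.
\end{enumerate}
Thus $\Gamma(4)=\Gamma(5)$, and this set consists of the $39$ portraits described in Appendix~\ref{app}.
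\end{thm}

\subsection{Points of bounded degree on dynamical modular curves}
The maps $f_c$ with a marked copy of $\calP$ are parametrized by a curve $X_1(\calP)$, which has degree $D(\calP)$ over the $c$-line. The results above rest on two theorems about these curves. We write $\gon_k(X)$ for the least degree of a nonconstant map $X\to\bbP^1$ defined over $k$.

\begin{thm}\label{thm:gon}
For every generic portrait $\calP$,
\[
\frac{D(\calP)}8\le\gon_\bbQ X_1(\calP)\le\max\left\{1,\frac{D(\calP)}4\right\}
\qquad\text{and}\qquad
\gon_\bbC X_1(\calP)\ge\frac{D(\calP)}{14}.
\]
\end{thm}

\begin{thm}\label{thm:curves}
Let $\calP$ be generic. The curve $X_1(\calP)$ has infinitely many points of degree at most $5$ over $\bbQ$ if and only if $D(\calP)\le24$.
\end{thm}

Theorem~\ref{thm:gon} is a dynamical counterpart of Abramovich's linear bound for classical modular curves \cite{Abr}. That the gonalities tend to infinity follows from \cite{DP}, where the bound obtained for a marked point of period $n$ is linear in $n$, hence logarithmic in the index. Ji and Xie \cite{JX} have proved growth to infinity for much more general families.

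Our lower bound over $\bbQ$ is modeled on Ogg's method \cite{Ogg} of counting cusps modulo a prime, which was brought to dynatomic curves in \cite{DKOPRW,DP}. The obstacle is that the reductions of these curves are not known to be irreducible. We use the arithmetic Hodge index theorem, together with the capacity of the Mandelbrot set, to show that the components modulo $3$ meet so often that Ogg's bound holds anyway. The idea of applying the Hodge index theorem to Green functions of discs around sections comes from Bost \cite{Bost}, and a related passage from connectivity of a special fiber to gonality is found in \cite{CKK}. Over $\bbC$ we combine the same inequality with the argument of Hersch and Li--Yau \cite{LY}.

\subsection{Points of higher degree}
We do not determine $\Gamma(d)$ exactly for $d\ge6$. If $\calP$ contains a $3$-cycle, then $X_1(\calP)$ maps with degree $D(\calP)/6$ to the rational curve $X_1(3)$, so $\calP\in\Gamma(D(\calP)/6)$ by Proposition~\ref{prop:realize}. The best constant in Theorem~\ref{thm:all}(b) therefore lies between $6$ and $16$.

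\begin{ques}
Is $D(\calP)\le6d$ for every $\calP\in\Gamma(d)$?
\end{ques}

By Theorem~\ref{thm:five} and the earlier classifications, the answer is yes for $d\le5$.

\subsection{Outline of the paper}
Sections~\ref{sec:dmc} and~\ref{sec:tools} contain the facts we need about $X_1(\calP)$ and about curves in general. Theorem~\ref{thm:gon} is proved in Section~\ref{sec:gon}, and Theorem~\ref{thm:curves} in Section~\ref{sec:five}. In Section~\ref{sec:realize} we pass from points on curves to exact realizations of portraits and deduce the remaining statements.

\section{Dynamical modular curves}\label{sec:dmc}

\subsection{Curves associated to portraits}\label{sec:curves}
Let $\calP$ be generic, and write $f(v)$ for the successor of a vertex $v$. The conditions
\[
z_v^2+c=z_{f(v)},\qquad z_v\ne z_w\quad(v\ne w)
\]
define a geometrically irreducible curve over $\bbQ$ \cite[Thm.~1.7]{Doyle}, and $X_1(\calP)$ is its smooth projective model. Formula \eqref{eq:index} counts the embeddings of $\calP$ into the graph of all complex preperiodic points of a general $f_c$. Hence $c:X_1(\calP)\to\bbP^1$ has degree $D(\calP)$, and a generic subportrait $\calP'$ gives a map $X_1(\calP)\to X_1(\calP')$ of degree $D(\calP)/D(\calP')$.

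The portrait $G(f_c,K)$ is generic unless $c=1/4$ or $0$ is preperiodic. In the second case $c$ is an algebraic integer whose conjugates have absolute value at most $2$, so there are finitely many exceptions of bounded degree. Consequently every $\calP\in\Gamma_k(d)$ is generic, and $X_1(\calP)$ has infinitely many points of degree at most $d$ over $k$.

The smallest generic portrait with an $n$-cycle gives the curve $X_1(n)$. Its affine model $\Phi_n(c,z)=0$, where $\Phi_n$ is the $n$th dynatomic polynomial, is smooth \cite{BT}. The quotient by the automorphism $z\mapsto f_c(z)$ is $X_0(n)$. For $n=3,4,5,6$ the genus of $X_1(n)$ is $0,2,14,34$, while $X_0(5)$ and $X_0(6)$ have genus $2$ and $4$ \cite{FPS}. We also use the following.

\begin{thm}[{\cite{Poonen}, \cite[Thm.~4.1 and App.~A]{DK}}]\label{thm:known}
The curve $X_1(\calP)$ has genus $0$ if $D(\calP)\le6$, is an elliptic curve of rank $0$ if $D(\calP)=8$, and has genus $2$ if $D(\calP)=12$. If $D(\calP)>12$, it has finitely many points of degree at most $2$, and so has genus at least $3$.
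\end{thm}

We recall some complex dynamics \cite{DH,BT}. The polynomial $\Phi_n(c,\cdot)$ has a multiple root only if $f_c$ has a cycle of length $m\mid n$ whose multiplier is a primitive $(n/m)$th root of unity. For a given $c$ this happens for at most one $n$. When it happens, the orbit of $0$ is infinite and $c$ lies in the Mandelbrot set $M$. The nonperiodic coordinates $z_v$ are obtained by taking square roots, and can vanish only when $0$ is preperiodic. In particular $c:X_1(\calP)\to\bbP^1$ is unramified over $\bbC\smallsetminus M$.

The poles of $c$ are the {\bf cusps}. If $c=-\tau^{-2}$, the inverse branches $\pm\tau^{-1}\sqrt{1+\tau^2z}$ of $f_c$ are contractions of $\tau^{-1}\bbQ[[\tau]]$. So all preperiodic points are Laurent series $\pm\tau^{-1}+\cdots$ over $\bbQ$, and recording the signs along an orbit identifies them with the eventually periodic sequences of signs (cf.\ \cite[Lem.~4.2]{DP}). For nonempty $\calP$ there are thus $D(\calP)/2$ cusps, all rational, and every $z_v$ has a simple pole at each of them.

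\subsection{Nodes and leaves}
Let $\calP^\circ$ be the smallest generic subportrait containing the cycles of $\calP$ of length at least $3$. The function field of $X_1(\calP)$ is obtained from that of $X_1(\calP^\circ)$ by adjoining the following square roots, which we call the {\bf nodes} of $\calP$:
\begin{itemize}
\item $r=\sqrt{1/4-c}$, if $\calP$ has fixed points; these are $1/2\pm r$;
\item $s=\sqrt{-3/4-c}$, if $\calP$ has a $2$-cycle; its points are $-1/2\pm s$;
\item one member of each pair $\pm z_v$ of coordinates of preperiod at least $2$.
\end{itemize}
If there are $N$ nodes, then $D(\calP)=2^ND(\calP^\circ)$. If $\calP^\circ=\emptyset$, the signs of the leading terms of the nodes at the cusps run through all of $\{\pm1\}^N/\pm1$.

For a node $z$ put $\ell_z=z^2+c$. When $\calP^\circ=\emptyset$, this is one of
\begin{equation}\label{eq:ell}
\tfrac14,\qquad-\tfrac34,\qquad-\tfrac12\pm r,\qquad\tfrac12\pm s,\qquad\pm y\quad(y\ne r,s\text{ a node}),
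\end{equation}
and different nodes give different expressions. A node appearing in $\ell_z$ is the {\bf parent} of $z$, and $z$ is its {\bf child}. A node without children is a {\bf leaf}. Deleting a leaf $z$ leaves a generic portrait $\calP-z$ of half the index. The curve $X_1(\calP-z)$ is the quotient of $X_1(\calP)$ by the involution $\sigma_z:z\mapsto-z$.

We call a leaf $z\ne r,s$ {\bf exceptional} if its connected component in $\calP$ contains a fixed point and two different nodes of equal preperiod. This requires at least four nodes.

\begin{lem}\label{lem:simple}
Suppose that $\calP$ has at most five nodes, that $z$ is a leaf which is not exceptional, and that $\calP-z\ne\emptyset$. Then $\ell_z-c$ has $D(\calP)/2$ zeros on $Y=X_1(\calP-z)$, all simple. Hence $\sigma_z$ has $D(\calP)/2$ fixed points.
\end{lem}

\begin{proof}
The function $\ell_z-c$ has a double pole at each cusp of $Y$, so we need only prove that each zero $Q$ is simple. If $z=r$ or $z=s$, then $c(Q)=1/4$ or $-3/4$. The critical orbit is then infinite, and $\Phi_n$ has a multiple root only for $n=1$ or $n=2$, respectively. So $c:Y\to\bbP^1$ is unramified at $Q$, as required.

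Now let $z$ have preperiod $m\ge2$ and eventual period $n$, and let $Y_0$ be the curve with function field $\bbQ(c,\ell_z)$. The norm of $\ell_z-c$ from $Y_0$ to the $c$-line is $\pm\Phi_n(c,-f_c^{m-1}(0))$, which has only simple roots \cite[Lem.~3.3]{DP}. It therefore suffices to show that $Y\to Y_0$ is unramified at $Q$.

Suppose it is ramified. As $0$ is preperiodic at $Q$, no periodic points collide there. So some other node $z'$, which is not up to sign a forward iterate of $z$, vanishes together with $z$ above $Q$. If $0$ is not periodic at $Q$, then $z$ and $z'$ both have the preperiod of $0$. If $0$ is periodic, then both have preperiod congruent to $1$ modulo $n$, because the negative of a nonzero periodic point is not periodic. In either case, after replacing one of them by a forward iterate, we have two vanishing nodes of equal preperiod. They are different, by the choice of $z'$ and because $z$ is a leaf.

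Their orbits in $\calP$ eventually merge, since periodic vertices have distinct values. Just before merging, after $j\ge1$ steps, they reach two opposite coordinates $\pm y$ of preperiod at least $2$. These have equal values, so $y=0$. Thus $0$ is periodic, $n\mid j$, and $y$ has preperiod at least $n+1$. We have found at least $n+2j\ge3n$ nodes. Hence $n=1$ and $z$ is exceptional, a contradiction.
\end{proof}

\section{Some tools from the theory of curves}\label{sec:tools}

All curves in this section are smooth, projective, and geometrically irreducible.

\begin{prop}[Castelnuovo--Severi {\cite[Thm.~3.11.3]{Sti}}]\label{prop:CS}
If $X\to X_i$ has degree $d_i$ for $i=1,2$, and the function fields of $X_1$ and $X_2$ generate that of $X$, then
\[
g(X)\le d_1g(X_1)+d_2g(X_2)+(d_1-1)(d_2-1).
\]
\end{prop}

\begin{thm}[Frey {\cite[Prop.~2]{Frey}}]\label{thm:frey}
If a curve $X$ over a number field $k$ has a $k$-point and infinitely many points of degree at most $d$ over $k$, then $\gon_k(X)\le2d$.
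\end{thm}

\begin{thm}[Kadets--Vogt]\label{thm:KV}
Let $X/\bbQ$ have genus at least $12$ and infinitely many points of degree at most $5$. Then $X$ has a nonconstant map over $\bbQ$, of degree at most $5$, to $\bbP^1$ or to an elliptic curve of positive rank.
\end{thm}

\begin{proof}
Let $\delta(X)$ be the least degree in which $X$ has infinitely many points. For $\delta(X)\le5$, \cite[Thm.~1.3]{KV} says that either $g(X)\le11$, or there is a map $\pi:X\to Y$ of degree at least $2$ with $\delta(X)=\delta(Y)\deg\pi$. If $\delta(Y)=1$, then $Y$ is $\bbP^1$ or an elliptic curve of positive rank. If $\delta(Y)=2$, then $Y$ is a double cover of such a curve \cite[Thm.~1.2(1)]{KV}.
\end{proof}

Let $\sigma$ be an involution of $X$, and let $\psi:X\to E$ be a map to an elliptic curve. We call $\psi$ {\bf odd} for $\sigma$ if $\psi+\psi\sigma$ is constant.

\begin{lem}\label{lem:odd}
Suppose that $\sigma$ and $\psi$ are defined over $\bbQ$, that $\sigma$ has $B$ fixed points, and that $\deg\psi=d\ge1$.
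\begin{enumerate}[\rm(a)]
\item If $\psi\sigma\ne\psi$, then $\psi+\psi\sigma$ induces a map $X/\sigma\to E$ of degree at most $2d-B/2$.
\item If $\psi+\psi\sigma$ is a constant $T$, then the fibers over the four solutions of $2Q=T$ divide the fixed points into four {\bf blocks}, which are permuted by Galois. The size of each block is at most $d$ and is congruent to $d$ modulo $2$.
\item If $\psi$ is odd and $d\le5$, then no fixed point has degree divisible by $7$.
\end{enumerate}
\end{lem}

\begin{proof}
The parallelogram law gives $\deg(\psi+\psi\sigma)+\deg(\psi-\psi\sigma)=4d$, and $\psi-\psi\sigma$ vanishes at the fixed points. This proves (a). In (b), both $\sigma$ and $Q\mapsto T-Q$ act by $-1$ on suitable local parameters at their fixed points, so $\psi$ has odd ramification index at each fixed point of $\sigma$. The other points of the four fibers are exchanged in pairs. Finally, a permutation group preserving a partition into at most four sets of size at most $5$ has order prime to $7$, which gives (c).
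\end{proof}

Let $\calX$ be a regular projective model of $X/\bbQ$ over $\bbZ$. An arithmetic divisor is a pair $\widehat V=(V,g)$, where $V$ is a divisor on $\calX$ and $g=-\log\|1_V\|$ for a smooth conjugation-invariant metric on $\mathcal O(V)$. We allow real linear combinations. With this normalization, $(0,F)^2=-\calE(F)$, where
\[
\calE(F):=\frac1{2\pi}\int_{X(\bbC)}|\nabla F|^2.
\]

\begin{thm}[Arithmetic Hodge index theorem \cite{Fal,Hri}; see also \cite{Bost}]\label{thm:hodge}
If $\widehat V$ has degree $0$ on the generic fiber, then $\widehat V^2\le0$.
\end{thm}

\section{The gonality of dynamical modular curves}\label{sec:gon}

In this section we prove Theorem~\ref{thm:gon}. Write $X=X_1(\calP)$ and $D=D(\calP)$.

The upper bound is clear if $D\le2$. Otherwise $\calP$ has a cycle of length at least $3$, or else $\calP^\circ=\emptyset$ and $\calP$ has two nodes. Let $y_1,y_2$ be two consecutive points of the cycle, or two nodes. Neither of $y_1\pm y_2$ is constant; in the first case this is because $y_1$ has degree greater than $2$ over $\bbQ(c)$. Each cusp is a simple pole of exactly one of these functions, and there are no other poles. So one of them has degree at most $D/4$.

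For the lower bounds we may assume that $\calP$ has fixed points, since adding them doubles $D$ and at most doubles the gonality. Let $h=D/2$ be the number of cusps. Let $\alpha$ be one of the fixed points, and put $\lambda=2\alpha$ and $q=1/\lambda$. Then $c=\lambda/2-\lambda^2/4$, and $\lambda:X\to\bbP^1$ has degree $h$.

\subsection{Neighborhoods of the cusps}

\begin{lem}\label{lem:model}
There is a regular projective model $\calX$ of $X$ over $\bbZ$ on which the cusps extend to pairwise disjoint sections, each having $q$ as a local equation.
\end{lem}

\begin{proof}
The functions $x_v=(\alpha-z_v)/\lambda$ generate $\bbQ(X)$ over $\bbQ(q)$ and satisfy
\[
x_v^2=x_v-qx_{f(v)}\qquad(v\in\calP).
\]
The $\bbZ[q]$-algebra $A$ defined by these relations is free on the squarefree monomials, and $A/qA$ is a product of copies of $\bbZ$. So its discriminant $\Delta\in\bbZ[q]$ has $\Delta(0)=\pm1$. The algebra $A[1/\Delta]$ is finite \'etale over $\bbZ[q,1/\Delta]$, and is therefore a product of regular domains. One of these has fraction field $\bbQ(X)$. Its reduction modulo $q$ is a direct factor of $A/qA$, hence is $\bbZ^h$. Thus the normalization of $\bbP^1_\bbZ$ in $\bbQ(X)$ is regular near $q=0$ and has the stated property. It remains to resolve its singularities, which does not alter the regular locus.
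\end{proof}

By \cite{DH}, there is a conformal map $\Psi$ from $\bbP^1(\bbC)\smallsetminus M$ onto the exterior of the unit disc, with $\Psi(c)\sim c$ at infinity. The map $\lambda\mapsto c$ is branched over $1/4\in M$ and $\infty$. Hence the preimage $\Omega$ of $\bbP^1(\bbC)\smallsetminus M$ in the $\lambda$-line is identified with the unit disc by
\[
w=(-\Psi(c))^{-1/2}=2q+O(q^2).
\]
The map $\lambda$ is unramified over $\Omega$. So $\lambda^{-1}(\Omega)$ is a disjoint union of discs $\Omega_P$, one for each cusp $P$, each with coordinate $w$.

Fix $\rho<1$ with $\log(2/\rho)\le3/4$, and a smooth probability measure $\eta$ with compact support in $(\rho,1)$. Define
\[
g_P=\int\log^+\frac{t}{|w|}\,d\eta(t)\quad\text{on }\Omega_P,\qquad g_P=0\quad\text{elsewhere}.
\]
Then $\widehat P=(P,g_P)$ is an arithmetic divisor on $\calX$. Its curvature $\mu_P$ is the $\eta$-average of the uniform probability measures on the circles $|w|=t$ in $\Omega_P$.

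\begin{prop}\label{prop:variance}
Let $\widehat V$ have degree $0$ on the generic fiber, and let $m$ be the mean of the $h$ numbers $\widehat V\cdot\widehat P$. Then
\[
\sum_P\bigl(\widehat V\cdot\widehat P-m\bigr)^2\le-\tfrac34\,\widehat V^2.
\]
\end{prop}

\begin{proof}
Different cusps have disjoint sections and disjoint discs, so the $\widehat P$ are pairwise orthogonal. The restriction of $\mathcal O(P)$ to $P$ is generated by $1_P/q$, and therefore
\[
\widehat P^2=\lim_{q\to0}\bigl(g_P+\log|q|\bigr)+\int g_P\,d\mu_P\ge\log(\rho/2)\ge-\tfrac34.
\]
Put $a_P=\widehat V\cdot\widehat P-m$ and $\widehat A=\sum a_P\widehat P$. Then $\widehat A$ has degree $0$, $\widehat A\cdot\widehat V=\sum a_P^2$, and $-\widehat A^2\le\frac34\sum a_P^2$. By Theorem~\ref{thm:hodge} we have the Cauchy--Schwarz inequality $(\widehat A\cdot\widehat V)^2\le\widehat A^2\,\widehat V^2$, and the result follows.
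\end{proof}

\subsection{The lower bound over $\bbQ$}
Suppose that $\phi\in\bbQ(X)$ is nonconstant of degree $e<h/4$. We may assume that $\phi$ is finite at the cusps. No fiber contains $h/4$ cusps, so there is a minimal $3$-adic ball containing $\phi(P)$ for at least $h/4$ cusps $P$. This ball is the union of three smaller ones. After an affine change of $\phi$ we may take it to be $3\bbZ_3$. The set $I=\{P:\phi(P)\in3\bbZ_3\}$ then has $xh$ elements, with $1/4\le x<3/4$.

Let $\calY$ be the blow-up of $\bbP^1_\bbZ$ at the point $0$ of the fiber above $3$, with exceptional curve $C$. After a sequence $\pi:\calX'\to\calX$ of blow-ups at closed points, $\phi$ extends to a morphism $\calX'\to\calY$. Taking intersection numbers over $\bbF_3$, and writing $P'$ for the strict transform of $P$, we have
\[
(\phi^*C)^2=-e,\qquad\phi^*C\cdot P'=1_I(P).
\]
Write $\phi^*C=\pi^*V+\sum n_iC_i$, where $V$ is supported above $3$, the $n_i$ are integers, and the $C_i$ are the total transforms of the exceptional curves of $\pi$ above $3$. This decomposition is orthogonal, and $C_i^2\le-1$. Moreover $C_i\cdot P'\in\{0,1\}$, and for each $i$ the value $1$ is taken by at most one cusp, because the sections are disjoint. Put $v_P=V\cdot P\in\bbZ$, with mean $\bar v$. Since $n_i^2\ge|n_i|$,
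\[
e\ge-V^2+\sum_P|1_I(P)-v_P|.
\]
Proposition~\ref{prop:variance}, applied to $(V,0)$, gives $-V^2\ge\frac43\log3\cdot\sum(v_P-\bar v)^2$. Hence
\[
e\ge\tfrac43\sum_P(v_P-\bar v)^2+\sum_P|1_I(P)-v_P|.
\]
Neither sum increases if each $v_P$ is replaced by the nearer of $0$ and $1$. If $yh$ of the new values equal $1$, we obtain
\[
e/h\ge\tfrac43y(1-y)+|x-y|.
\]
The right side is concave in $y$ on $[0,x]$ and on $[x,1]$. Its values at $y=0,x,1$ are $x$, $\frac43x(1-x)$, and $1-x$, all of which are at least $1/4$. This contradiction proves that $\gon_\bbQ X\ge h/4=D/8$.

\subsection{The lower bound over $\bbC$}
Let $\phi:X(\bbC)\to\bbP^1(\bbC)=S^2\subset\bbR^3$ be holomorphic of degree $e\ge1$, with coordinates $F_1,F_2,F_3$. Conformality gives $\sum_i\calE(F_i)=4e$. Put $m_{iP}=\int F_i\,d\mu_P$. By Hersch's lemma (see \cite{LY}), any measure on $S^2$ without atoms can be given barycenter $0$ by a M\"obius transformation. We may thus assume that $\sum_Pm_{iP}=0$ for each $i$.

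Replacing $F_i$ by its conjugation-invariant part preserves the $m_{iP}$ and does not increase $\calE$. So Proposition~\ref{prop:variance} gives $\sum_Pm_{iP}^2\le\frac34\calE(F_i)$. We also have
\begin{equation}\label{eq:poincare}
\int(F_i-m_{iP})^2\,d\mu_P\le\frac1{2\pi}\int_{\Omega_P}|\nabla F_i|^2.
\end{equation}
Indeed, write $F_i=\sum_ja_j(t)\exp(\sqrt{-1}\,j\theta)$ in polar coordinates. The $j$th term contributes $\int_0^1(|a_j'|^2+j^2|a_j|^2/t^2)\,t\,dt$ to the right side. For $j\ne0$ this is at least $\sup|a_j|^2$. For $j=0$ it is at least the squared oscillation of $a_0$ on $(\rho,1)$, since $\log(1/\rho)\le1$.

Summing \eqref{eq:poincare} over $i$ and $P$, we find
\[
h=\sum_{i,P}\int F_i^2\,d\mu_P\le\left(\tfrac34+1\right)\cdot4e=7e.
\]
Thus $e\ge D/14$, and Theorem~\ref{thm:gon} is proved.\qed

\section{Dynamical modular curves with infinitely many points of degree at most five}\label{sec:five}

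One direction of Theorem~\ref{thm:curves} comes from the following lemma.

\begin{lem}\label{lem:quartic}
If $D(\calP)\le24$, then $X_1(\calP)$ has a function of degree exactly $4$ over $\bbQ$.
\end{lem}

\begin{proof}
By \eqref{eq:index}, the index is at most $12$ or is one of $16,18,24$. If it is at most $12$, the genus is at most $2$, and $|4P|$ has no base points for a cusp $P$. If it is $16$, the sum of two nodes has poles at four of the eight cusps. If it is $18$, there are two $3$-cycles, whose signs at a cusp are $(+,+,-)$ and $(-,-,+)$. The sum of one point from each then has poles at four of the nine cusps. If it is $24$, deleting a leaf gives a map of degree $2$ to a curve of genus $2$.
\end{proof}

For the converse, suppose that $D(\calP)>24$ and that $X=X_1(\calP)$ has infinitely many points of degree at most $5$. Theorems~\ref{thm:gon} and~\ref{thm:frey} give $D(\calP)\le80$. So the list of cycle lengths of $\calP^\circ$ is one of
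\[
(\ ),\quad(3),\quad(4),\quad(3,3),\quad(5),\quad(6),\quad(4,3),
\]
with respective indices $1,6,12,18,30,54,72$. We delete leaves for as long as the index stays above $24$. Then either $\calP=\calP^\circ$ has index $30$, $54$, or $72$, or else $\calP$ has a leaf and has index $32$, $36$, or $48$. We derive a contradiction in each case.

\subsection{Portraits without leaves}
The three curves have genus $14$, $34$, and $49$. The last value follows from the Riemann--Hurwitz formula for the map of degree $6$ to $X_1(4)$. Indeed, $X_1(3)\to\bbP^1$ has total ramification $7$ over finite values of $c$, and $X_1(4)$ is unramified over these values, so $2g-2=6\cdot2+12\cdot7$. In each case let $\psi$ be the map given by Theorem~\ref{thm:KV}, and let $d\le5$ be its degree.

\smallskip\noindent\textbf{Index $72$.} Here $\gon_\bbQ X\ge9$, so $d=5$ and the target is elliptic. Proposition~\ref{prop:CS}, applied to $\psi$ and the map to $X_1(4)$, gives $49\le12+5+20$, which is false.

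\smallskip\noindent\textbf{Index $54$.} Here $X=X_1(6)$ and $\gon_\bbQ X\ge7$, so $d\in\{4,5\}$ and the target is an elliptic curve $E$. The automorphism $\sigma:z\mapsto f_c(z)$ has a fixed point on $X$, coming from a fixed point of $f_c$ whose multiplier is a primitive sixth root of unity. If $\sigma$ preserved $L=\psi^*\bbQ(E)$, it would act on $E$ as $Q\mapsto\pm Q+T$ with a fixed point. Then $\sigma^2$ would act trivially on $L$, forcing $3\mid d$. So $\sigma L\ne L$.

Since $34>d^2+1$, Proposition~\ref{prop:CS} shows that $L$ and $\sigma L$ generate a proper subfield of $\bbQ(X)$. Hence $d=4$, and the subfield defines a double cover $X\to Z$ with $g(Z)\le5$. Two different double covers of this kind would give $34\le21$, so $\sigma$ acts on $Z$, with order $3$ or $6$. If the order is $3$, then $Z/\sigma=X_0(6)$ has genus $4$, and $g(Z)\ge10$. If the order is $6$, then $Z/\sigma$ has genus at most $1$ and is doubly covered by $X_0(6)$. This is impossible too, because $X_0(6)$ is not hyperelliptic and has simple Jacobian \cite{Stoll}.

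\smallskip\noindent\textbf{Index $30$.} Here $X=X_1(5)$. We first show that $X$ covers no elliptic curve over $\bbQ$. Put $\lambda=2z$ and $y_i=f_c^{i+1}(z)-f_c^i(z)$. Then
\[
y_{i+1}=y_i\bigl(y_i+\lambda+2y_0+\dots+2y_{i-1}\bigr),\qquad\Phi_5=(y_0+\dots+y_4)/y_0,
\]
so $\Phi_5\in\bbZ[\lambda,y_0]$. Modulo $2$, the recursion is the Carlitz action $y\mapsto y^2+\lambda y$. So $\Phi_5$ reduces to the equation of the cyclotomic function field over $\bbF_2(\lambda)$ of prime conductor $\mathfrak p=\lambda^4+\lambda^3+\lambda^2+\lambda+1$. By \cite[Chs.~12, 16]{Rosen}, this field has constant field $\bbF_2$ and genus $14$. The numerator of its zeta function is the product of the quadratic polynomials
\[
\frac{L(\chi,u)}{1-u}=1+\bigl(1+\chi(\lambda)+\chi(\lambda+1)\bigr)u+\cdots
\]
over the nontrivial characters $\chi$ of $(\bbF_2[\lambda]/\mathfrak p)^\times$. As the genus has not dropped, $X$ has good reduction at $2$, and this is the function field of the reduction \cite[Cor.~10.1.25]{Liu}.

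A Frobenius eigenvalue of an elliptic curve over $\bbF_2$ generates $\bbQ(\sqrt{-1})$, $\bbQ(\sqrt{-2})$, or $\bbQ(\sqrt{-7})$, none of which lies in $\bbQ(\zeta_{15})$. If $X$ covered an elliptic curve, one of the quadratic factors would therefore have rational coefficients. But $\lambda+1$ generates the unit group, and $\lambda\equiv(\lambda+1)^{-3}$. So $\xi+\xi^{-3}$ would be real for a fifteenth root of unity $\xi\ne1$. This requires $\xi^2=1$ or $\xi^4=-1$, which is impossible.

Thus $\psi$ maps to $\bbP^1$, and $d\in\{4,5\}$ by Theorem~\ref{thm:gon}. The field $\bbQ(\psi)$ has five distinct conjugates under $z\mapsto f_c(z)$. For otherwise, as $\operatorname{PGL}_2(\bbQ)$ has no element of order $5$, the map $\psi$ would factor through the genus $2$ curve $X_0(5)$, giving $d\ge10$. Let $\psi_1,\psi_2,\psi_3$ generate three of these conjugates.

If $d=4$, Proposition~\ref{prop:CS} shows that $\bbQ(\psi_1,\psi_2)$ has index $2$ in $\bbQ(X)$ and genus at most $1$. Both genera have been excluded. If $d=5$, the space $V=\langle1,\psi_1,\psi_2,\psi_1\psi_2\rangle$ maps $X$ birationally into a smooth quadric surface. The five points of a general fiber of $\psi_3$ are not collinear, since a line through them would belong to a ruling. Taking this fiber as the polar divisor of $\psi_3$, we see that $\dim(V\cap\psi_3V)\le1$, so $\dim(V+\psi_3V)\ge7$. Hence $X$ is birational to a nondegenerate curve of degree at most $15$ in $\bbP^6$ or $\bbP^7$. Castelnuovo's bound gives $g(X)\le13$, a contradiction.

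\subsection{Portraits of index $36$ and $48$}
We keep the assumption that $X$ has infinitely many points of degree at most $5$.

\begin{lem}\label{lem:leaf}
Suppose that $D(\calP)\ge32$ and that $\sigma_z$ has at least $14$ fixed points for some leaf $z$. Then there is a map $\psi:X\to E$ over $\bbQ$, of degree $1\le d\le5$, to an elliptic curve of positive rank. For every leaf $y$ we have $\psi\sigma_y\ne\psi$, and $\psi$ is odd for $\sigma_y$ if $\sigma_y$ has at least $4d-4$ fixed points.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:known}, each $X/\sigma_y$ has genus at least $3$ and has no nonconstant map of degree at most $2$ to a curve with infinitely many rational points. Riemann--Hurwitz gives $g(X)\ge12$. So Theorem~\ref{thm:KV} provides $\psi$, and $\psi$ factors through no $X/\sigma_y$. If the target were $\bbP^1$, Proposition~\ref{prop:CS} would allow $\sigma_z$ at most $2d\le10$ fixed points. The last claim follows from Lemma~\ref{lem:odd}(a).
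\end{proof}

If $D(\calP)=48$, there are at most three nodes. For a leaf $z$, Lemma~\ref{lem:simple} gives $24$ fixed points. So $\psi$ is odd, and Lemma~\ref{lem:odd}(b) gives $24\le4d$, which is false.

If $D(\calP)=36$, then $\calP$ has two $3$-cycles and one node $z$, and $\sigma_z$ has $18$ fixed points. The blocks must have sizes $(5,5,5,3)$. Complex conjugation preserves the last block, so one fixed point is real. But the fixed points lie over $c=1/4$, over $c=-3/4$, or over the roots of
\[
\Phi_3(c,-c)=(c^3+c^2)^2+(c^2+c)^2+1,
\]
and these roots are not real. The sum $t$ of a $3$-cycle satisfies $t^2+t+c+2=0$, so a real point has $c\le-7/4$. This is a contradiction.

\subsection{Portraits of index $32$}
Now $\calP^\circ=\emptyset$ and there are five nodes. If some $\sigma_z$ has $16$ fixed points, then Lemma~\ref{lem:leaf} applies, $\psi$ is odd for $\sigma_z$, and the blocks have sizes
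\begin{equation}\label{eq:blocks}
(4,4,4,4)\ \text{ with }d=4,\qquad\text{or}\qquad(5,5,5,1),\ (5,5,3,3)\ \text{ with }d=5.
\end{equation}

\smallskip\noindent\textbf{Case 1: there is only one leaf.} The leaf is not exceptional. There are coordinates $v_1,\dots,v_5$ such that $v_j$ has preperiod $j$ and $f_c(v_j)=v_{j-1}$, and they lead to a cycle of length $1$ or $2$. Let $w_j$ be the periodic coordinate with $f_c^j(w_j)=f_c^j(v_j)$, and put $x_j=v_j-w_j$. Then $x_1=-2w_1$, each $2w_j$ equals $-x_1$ or $x_1-2$, and
\[
x_{j-1}=x_j(x_j+2w_j)\qquad(2\le j\le5).
\]
After homogenizing, these equations define a model of $X$ in $\bbP^5_\bbZ$, whose reduction modulo $2$ is
\[
\overline X:\quad x_0x_{j-1}=x_j(x_j+x_1)\qquad(2\le j\le5).
\]
The hyperplane $x_1=0$ meets $\overline X$ only at $O=(1:0:\dots:0)$. The Jacobian minor in $x_2,\dots,x_5$ is $x_1^4$, and at $O$ the minor in $x_1,\dots,x_4$ is $1$. So $\overline X$ is a smooth complete intersection of degree $16$. The equations show that $x_1,\dots,x_5$ vanish at $O$ to orders $16,8,4,2,1$. Hence $L(16O)$ has the basis $x_0/x_1,\dots,x_5/x_1$, with pole orders
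\[
16,\ 0,\ 8,\ 12,\ 14,\ 15.
\]
The involution $\sigma$ of the leaf reduces to $x_5\mapsto x_5+x_1$, whose only fixed point is $O$.

Since $X$ has good reduction at $2$, so does $E$, and $\psi$ reduces to a map $\overline\psi$ of degree $d$. By \eqref{eq:blocks}, some fiber of $\psi$ consists of $d$ fixed points of $\sigma$. Therefore $\overline\psi^*Q=dO$ for some point $Q$, and $\overline\psi^*L(3Q)\subset L(16O)$ contains functions with pole orders $2d$ and $3d$. This forces $d=4$ and $\overline\psi^*L(3Q)=\langle1,x_2/x_1,x_3/x_1\rangle$. Thus $\overline\psi\sigma=\overline\psi$. As $\psi$ is odd, $2\overline\psi$ is constant, a contradiction.

\smallskip\noindent\textbf{Case 2: there are two leaves $z_1,z_2$, and no leaf is exceptional.} Let $y_1,y_2,y_3$ be the other nodes. Let $W=X_1(\calP-z_1-z_2)$, a curve of genus $1$, and let $H$ be the sum of its four cusps. Then $L(H)=\langle1,y_1,y_2,y_3\rangle$. By Lemma~\ref{lem:simple}, the function $u_i=z_i^2$ on $W$ has divisor $B_i-2H$, with $B_i$ reduced of degree $8$.

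The map $\psi$ is odd for both $\sigma_{z_i}$, so these induce commuting involutions of $E$, each with four fixed points. The two involutions differ, since otherwise $32$ points would lie in four fibers of $\psi$. So over $\QQbar$ we can present $E$ as
\[
w_1^2=p_1(x),\qquad w_2^2=p_2(x),
\]
where $p_1,p_2$ are quadratic polynomials with four distinct roots in all, and $\sigma_{z_i}$ changes the sign of $w_i$ only. Then $x$ and $t_i=z_i/w_i$ are functions on $W$, the degree of $x$ is $d$, and $u_i=t_i^2p_i(x)$. Let $F$ be the polar divisor of $x$. We obtain
\[
\Div p_i(x)=B_i+2R_i-2F,\qquad\Div t_i=F-H-R_i,
\]
where $R_1,R_2$ are effective divisors of degree $d-4$ with disjoint supports. If $d=5$, then $t_1/t_2$ has degree $1$, which is impossible in genus $1$.

So $d=4$, and $t_1/t_2$ is constant. The space $S=\langle t_1,xt_1\rangle$ lies in $L(H)$, and each $u_i$ is given by a nondegenerate quadratic form in a basis of $S$. Regard this form as a polynomial $U_i$ in $y_1,y_2,y_3$. On $W$ we have $-c=y_j^2-\ell_{y_j}$ for each $j$, and the differences of these three expressions span the pencil of quadrics containing $W\subset\bbP^3$. Hence there are polynomial identities
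\begin{equation}\label{eq:quadrics}
U_i=\ell_{z_i}+\sum_{j=1}^3m_{ij}\bigl(y_j^2-\ell_{y_j}\bigr),\qquad\sum_jm_{ij}=1.
\end{equation}

Suppose first that $1\in S$. Comparing terms of degree $2$ in \eqref{eq:quadrics} shows that $S=\langle1,y\rangle$ for a node $y$, and that $\ell_{z_i}-\ell_y\in S$. By \eqref{eq:ell}, $y$ has no parent, and neither $z_i$ has a parent other than $y$. So $y,z_1,z_2$ are the nodes of a subportrait $\calP'$ of index $8$. The subfields $\bbQ(y,z_1,z_2)$ and $\psi^*\bbQ(E)$ of $\bbQ(X)$ agree over $\QQbar$, hence are equal. Thus $E\cong X_1(\calP')$ has rank $0$, a contradiction.

Suppose next that $1\notin S$. The terms of degree $2$ in each $U_i$ then form a quadratic form of rank $2$. After renumbering, $S=\langle y_1-\beta_1,y_2-\beta_2\rangle$ for constants $\beta_j$, and
\[
U_i=m_{i1}(y_1-\beta_1)^2+m_{i2}(y_2-\beta_2)^2,\qquad m_{i1}m_{i2}\ne0,\qquad m_{i3}=0.
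\]
Put $n_j=\ell_{y_j}-2\beta_jy_j+\beta_j^2$. Then \eqref{eq:quadrics} reads $\ell_{z_i}=m_{i1}n_1+m_{i2}n_2$. Since $\ell_{z_1}\ne\ell_{z_2}$, the four polynomials $\ell_{z_1},\ell_{z_2},n_1,n_2$ are distinct points of an affine line. No three of the expressions \eqref{eq:ell} are collinear: two of them would have to involve the same node, and the third would be their midpoint, but this is $0$ or $\pm1/2$. Hence $\beta_1\beta_2\ne0$. So $y_j$ occurs in $n_j$, and therefore in $\ell_{z_1}$ or $\ell_{z_2}$. It follows that $y_1$ and $y_2$ are the parents of $z_1$ and $z_2$, in some order, and that both occur in both $n_1$ and $n_2$. Then each of $y_1,y_2$ is the parent of the other, which is absurd.

\smallskip\noindent\textbf{Case 3: there is an exceptional leaf.} Let $a,a'$ denote the children of $r$, let $b,b'$ be those of $a$, and let $e,e'$ be those of $b$. Thus, for a fixed point $\alpha$,
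\[
a^2+c=-\alpha,\qquad b^2+c=a,\qquad b'^2+c=-a,\qquad e^2+c=b,\qquad e'^2+c=-b.
\]
Up to isomorphism, the set of nodes is $\{r,a,b,b',z\}$ with $z\in\{s,a',e\}$, or is $\{r,a,b,e,e'\}$.

Suppose that $z=s$ or $z=a'$. By Lemma~\ref{lem:simple}, $\sigma_z$ has $16$ fixed points. At such a point $(c,\alpha)$ is one of $(-\frac34,\frac32)$, $(-\frac34,-\frac12)$, $(0,1)$, $(-2,-1)$, and $b^2$ is accordingly
\[
\tfrac34\pm\tfrac12\sqrt{-3},\qquad\tfrac34\pm\tfrac12\sqrt5,\qquad\pm\sqrt{-1},\qquad2\pm\sqrt3.
\]
In each case $b$ has degree $4$. So no Galois-stable set of fixed points has size $1$ or $6$, and \eqref{eq:blocks} gives $d=4$. On the curve with nodes $r,a,z$, the functions $a-c$ and $-a-c$ have eight simple zeros each. They share exactly two, namely the points where $a=c=0$. Hence $\sigma_b$ and $\sigma_{b'}$ have $12$ fixed points each, and $\sigma_b\sigma_{b'}$ also has a fixed point. By Lemma~\ref{lem:leaf}, $\psi+\psi\sigma_b$ and $\psi+\psi\sigma_{b'}$ are constant. The constants are equal, as one sees by evaluating at a fixed point of $\sigma_b\sigma_{b'}$. So $24$ points lie in four fibers of $\psi$, a contradiction.

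In the two remaining cases let $W$ be the curve with nodes $r,a,b$. Each of $\pm b-c$ has eight simple zeros on $W$, lying over the roots of
\[
f_c^4(0)+f_c^3(0)=c\,(c^7+4c^6+6c^5+6c^4+6c^3+4c^2+2c+2).
\]
The second factor is Eisenstein at $2$, so seven of the zeros have degree $7$.

If the nodes are $r,a,b,b',e$, then adjoining $b'$ is unramified at every zero of $b-c$. Indeed, $b'^2=-c^2-2c\ne0$ at seven of them, and $(b'/b)^2=-1$ at the one with $c=0$. So $\sigma_e$ has $16$ fixed points and $\psi$ is odd for $\sigma_e$. This contradicts Lemma~\ref{lem:odd}(c).

If the nodes are $r,a,b,e,e'$, then $\sigma_e$ has $14$ fixed points with $c\ne0$, so Lemma~\ref{lem:leaf} applies. By Lemma~\ref{lem:odd}(c), $\psi$ is not odd for $\sigma_e$. By Lemma~\ref{lem:odd}(a), we get a nonconstant map $\psi':X/\sigma_e\to E$ of degree at most $3$. The map $\psi'+\psi'\sigma_{e'}$ factors through $W$, and is constant because $W$ has rank $0$ and $E$ does not. So $\psi'$ is odd for $\sigma_{e'}$, which again contradicts Lemma~\ref{lem:odd}(c).

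This completes the proof of Theorem~\ref{thm:curves}.\qed

\section{Preperiodic portraits realized infinitely often}\label{sec:realize}

A point of $X_1(\calP)$ only exhibits $\calP$ as a subportrait of some $G(f_c,K)$. To obtain equality we follow the method of \cite[\S5]{DK}, also used in \cite{DG}, which combines Hilbert irreducibility with a local bound on periods.

\begin{prop}\label{prop:realize}
Suppose that $X_1(\calP)$ has a function $\phi$ of degree $d\ge1$ over $\bbQ$, and let $k$ be a number field. Then for infinitely many $c$ there is an extension $K/k$ of degree exactly $d$ with $c\in K$ and $G(f_c,K)\cong\calP$.
\end{prop}

\begin{proof}
Consider the characteristic polynomial of $c$ over $\bbQ(\phi)$. Choose $t_0\in\bbQ$ at which its coefficients are finite, and a prime $p$ at which their values are integral. For $t\in\bbQ$ sufficiently close to $t_0$ in $\bbQ_p$, the value of $c$ at any $Q\in\phi^{-1}(t)$ is integral above $p$. The lengths of polynomial cycles in the integers of a $p$-adic field are bounded in terms of $p$ and the degree of the field \cite{Pezda}. So the cycles of $f_{c(Q)}$ in $k(Q)$ have length at most some $B$ independent of $t$.

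Consider the generic portraits $\calP'$ obtained from $\calP$ by adding one pair of preimages, or one cycle of length at most $B$ together with its preimages (both fixed points being added at once). There are finitely many of these, and each $X_1(\calP')\to X_1(\calP)$ has degree at least $2$. By Hilbert's irreducibility theorem with $p$-adic approximation \cite[Ch.~9]{Lang}, there are infinitely many $t\in\bbQ$ near $t_0$ whose fibers in $X_1(\calP)$ and in all the $X_1(\calP')$ are reduced and irreducible over $k$. For such $t$, the field $K=k(Q)$ has degree $d$ over $k$, and $Q$ lifts to no $K$-point of any $X_1(\calP')$.

After discarding finitely many $t$, the portrait $G(f_{c(Q)},K)$ is generic, and the points above $c(Q)$ on all these curves correspond to embeddings of the portraits. If the embedding of $\calP$ given by $Q$ were not surjective, it would extend to some $\calP'$, and $Q$ would lift. Hence $G(f_{c(Q)},K)\cong\calP$.
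\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Part (a) follows from the upper bound in Theorem~\ref{thm:gon} and Proposition~\ref{prop:realize}. If $\calP\in\Gamma_k(d)$, then $\gon_kX_1(\calP)\le2d$ by Theorem~\ref{thm:frey}. The two lower bounds in Theorem~\ref{thm:gon} now give (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Clearly (i) implies (ii). Theorem~\ref{thm:curves} shows that (ii) implies (iii). Lemma~\ref{lem:quartic} and Proposition~\ref{prop:realize} show that (iii) implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
We have $2^{n-1}\le\nu(n)\le2^n$, so the statement about cycles follows from Theorem~\ref{thm:all}. Now let $\calP$ be generic, with $2N$ vertices and $\kappa$ cycles. Then $N=t+\sum nk_n$. From \eqref{eq:index} and the inequality $R(R-1)\cdots(R-j+1)\ge(R/3)^j$ for $0\le j\le R$, we get
\[
6^{-\kappa}2^N\le D(\calP)\le2^N.
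\]
There are at most $2\sqrt N$ cycles of length at most $\frac12\log_2N$, and at most $2N/\log_2N$ longer ones. So $\kappa=o(N)$ and $\log_2D(\calP)\sim N$. Generic portraits exist for every $N\ge2$, and Theorem~\ref{thm:all} completes the proof.
\end{proof}

\appendix
\section{The portraits in $\Gamma(4)=\Gamma(5)$}\label{app}

A generic portrait has index at most $24$ exactly when its list of cycle lengths appears below and its number of vertices is one of those shown. The last column gives the number of isomorphism classes for each number of vertices.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Cycle lengths & Vertices & Index & Portraits\\\hline
$(\ )$ & $0$ & $1$ & $1$\\
$(1,1)$ & $4,6,8,10$ & $2,4,8,16$ & $1,1,2,3$\\
$(2)$ & $4,6,8,10$ & $2,4,8,16$ & $1,1,2,3$\\
$(2,1,1)$ & $8,10,12$ & $4,8,16$ & $1,2,5$\\
$(3)$ & $6,8,10$ & $6,12,24$ & $1,1,2$\\
$(3,1,1)$ & $10,12$ & $12,24$ & $1,2$\\
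$(3,2)$ & $10,12$ & $12,24$ & $1,2$\\
$(3,2,1,1)$ & $14$ & $24$ & $1$\\
$(3,3)$ & $12$ & $18$ & $1$\\
$(4)$ & $8,10$ & $12,24$ & $1,1$\\
$(4,1,1)$ & $12$ & $24$ & $1$\\
$(4,2)$ & $12$ & $24$ & $1$\\\hline
\end{tabular}
\end{center}

\end{document}
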